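# Pseudostable curves and the K-moduli space of moduli spaces of rank two bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** The moduli space of rank two bundles with fixed determinant of odd degree on a smooth curve of genus $g$ is a K-stable Fano manifold, so K-moduli theory compactifies $M_g$. Xu and Zhuang asked for a modular interpretation of the boundary. We answer this for $g=3$ and $g=4$: the normalization of the compactification is Schubert's moduli space of pseudostable curves, and every point is represented by an explicit Fano variety built from conformal blocks. In every genus we identify the limit at the general point of each boundary divisor of $\overline M_g$. At a separating node the limit depends on a parity, and the degree has to be odd on the side of smaller genus.

## 1. Introduction

We study degenerations of the moduli space $N_C$ of stable rank 2 bundles with fixed determinant of odd degree on a smooth complex curve $C$ of genus $g\ge3$. Keller [Ke] proved by degeneration that the Fano manifold $N_C$ is K-stable for general $C$, and Cheltsov–Ross [CR] proved this for every $C$. Let $\mathcal K_g$ be the reduced closure of the points $[N_C]$ in the K-moduli space. It is projective, and we have a morphism
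$$\kappa\colon M_g\to\mathcal K_g,$$
which is birational by the Torelli theorem [MN].

Xu–Zhuang ask for a modular interpretation of the limit points of $\mathcal K_g$ [XZ, Problem 9(2)]. For $g=2$ the varieties are intersections of two quadrics, and the answer is known by Spotti–Sun [SS]. We settle the next two genera, and describe the general boundary points in all genera.

**Fano varieties attached to stable curves.** Let $C$ be a stable curve of genus $g$. A separating node is *balanced* if its two sides have the same genus. An *elliptic tail* is a side of genus one. We choose a line bundle $\Lambda$ on $C$ of odd degree such that

(P) $\Lambda$ has odd degree on the side of smaller genus of every unbalanced separating node.

This is possible because the smaller sides are nested or disjoint, and do not cover $C$. We *cut* $C$ at the balanced nodes, and at the non-separating nodes outside elliptic tails. Consider the stack of rank 2 bundles with determinant $\Lambda$ on the resulting partial normalization, together with a map of rank one between the two fibers over each cut node. We write $X_C$ for its anticanonical model. It is a klt Fano variety of dimension $3g-3$, and it does not depend on the moduli of the elliptic tails.

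**Theorem A.** *Assume that every separating node of $C$ is balanced or attaches an elliptic tail. If $g\ge5$, assume also that every rational component contains a non-separating node. Then $X_C$ is K-semistable, and $\kappa$ extends to a neighborhood of $[C]\in\overline M_g$ with $\kappa(C)=[X_C]$.*

*If at most one component of $C$ is neither an elliptic tail nor a three-pointed rational curve, then $X_C$ is K-polystable.*

Thus a curve with an elliptic tail gives a limit on which $\mathrm{PGL}_2$ acts. For the remaining separating nodes we prove the following.

**Theorem B.** *Let $1\le i<g/2$ and let $C$ be a general curve in the boundary divisor $\Delta_i$. Then $X_C$ is K-semistable and $\kappa(C)=[X_C]$. The variety obtained from the opposite parity is K-unstable.*

**The K-moduli space in genus three and four.** For $g\le 4$ every stable curve satisfies the assumptions of Theorem A. Let $\overline M_g^{\,\mathrm{ps}}$ be the moduli space of pseudostable curves [Sch], in which elliptic tails are replaced by cusps. Our main result is

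**Theorem C.** *Let $g=3$ or $g=4$. Then $C\mapsto[X_C]$ is a surjective morphism $\overline M_g\to\mathcal K_g$. It factors through $\overline M_g^{\,\mathrm{ps}}$, and the induced morphism $\overline M_g^{\,\mathrm{ps}}\to\mathcal K_g$ is the normalization.*

We do not prove Theorem C for $g\ge5$. Remark 6.1 says what is missing.

**Relation to earlier work.** Limits of $N_C$ given by algebras of conformal blocks were constructed by Manon, Belkale–Gibney and Moon–Yoo [Ma, BG, MY]. The issue is to find the K-semistable ones.

Sections 3 and 4 adapt three ideas of Cheltsov–Ross to parabolic bundles with arbitrary weights: a parity argument which places a Prym variety in the center of a valuation, differential operators obtained as commutators with heat operators, and Hecke curves meeting the Prym variety twice. We treat one component at a time, by a refinement in the spirit of [Zh1, AZ]. Separating nodes are controlled by the sign computed in Appendix A and by the symmetry of Section 2.3.

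## 2. Degenerations of moduli spaces of vector bundles

### 2.1. Conformal blocks

Let $B$ be a connected nodal curve with a line bundle $\Lambda$ and smooth marked points. Consider the stack of rank 2 bundles with determinant $\Lambda$ and a *flag*, i.e. a line in the fiber, at each marked point. Let $L_{\lambda;k}$ be the line bundle of level $k$ and of degree $\lambda_i$ in the $i$th flag. The anticanonical bundle is $L_{2,\dots,2;4}$.

The space $V_B(\lambda;k)=\mathrm H^0(L_{\lambda;k})$ is a space of conformal blocks, with an extra insertion of weight $k$ on each component of odd degree [LS, BF]. These spaces vanish unless $0\le\lambda_i\le k$, and they form vector bundles in families [TUY].

Their dimension counts the integral weightings of a trivalent graph which satisfy the fusion rules. At a vertex of even degree, the three weights satisfy the triangle inequalities and have even sum at most $2k$. At a vertex of odd degree one first replaces one weight $\lambda$ by $k-\lambda$. See [BGM, §2.2] for the resulting polytopes.

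Hecke transformation at a flag identifies the stacks for the two parities of $\Lambda$, and replaces $\lambda_i$ by $k-\lambda_i$.

### 2.2. Gluing by maps of rank one

Let $\Lambda$ be any line bundle of odd degree on a stable curve $C$, and let $I$ be any set of nodes. Let $\mathcal X_I$ be the stack from the introduction, with the nodes in $I$ cut. Taking kernels and images makes it a $\mathbb G_m^I$-torsor over a product of stacks of parabolic bundles. Hence its anticanonical ring $R=\bigoplus R_m$ is given by
$$R_m=\bigoplus_{\lambda\in\mathbb Z^I}\ \bigotimes_B V_B(\lambda;4m), \tag{1}$$
where $B$ runs over the connected components of the partial normalization. The torus $T_0=\mathbb G_m^I$ acts on the summands with weights $\lambda_e-2m$. We set $X_I=\operatorname{Proj}R$.

**Proposition 2.1.** *The variety $X_I$ is a klt Fano variety birational to $\mathcal X_I$, and this birational map identifies $R_m$ with $\mathrm H^0(X_I,-mK)$ for divisible $m$. If $X_I$ is K-semistable, then $\kappa$ extends to a neighborhood of $[C]$ and $\kappa(C)=[X_I]$.*

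*Proof.* For $I\subset I'$ consider non-zero gluing maps of determinant $t$ at the nodes in $I'\setminus I$. The polynomials on $2\times2$ matrices are $\bigoplus_\lambda(\mathrm{Sym}^\lambda\otimes\mathrm{Sym}^\lambda)[\det]$. So we obtain a flat $\mathbb G_m$-equivariant degeneration of the ring for $I$ to the ring for $I'$, which is Manon's degeneration [Ma].

Suppose first that all nodes are cut. Add marked points until each component has a large odd number of them. Then $\bigoplus_{\lambda,k} V_B(\lambda;k)$ is the Cox ring of a smooth Fano variety, the moduli space of parabolic bundles with the anticanonical weights. It is finitely generated and log terminal [GOST]. The ring $R$ consists of the invariants of a diagonalizable group in a tensor product of such rings. Hence it has rational singularities by Boutot's theorem.

By Elkik's theorem, $R$ is then a finitely generated domain with rational singularities for every $I$. It has the Hilbert function of the anticanonical ring of a smooth fiber, so it is Gorenstein by Stanley's criterion. Therefore $\operatorname{Spec}R$ has canonical singularities.

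A general object of $\mathcal X_I$ has automorphism group $\pm1$. The field $\mathbb C(X_I)$ is algebraically closed in the function field of $\mathcal X_I$, because $R$ is a full ring of sections. Both have transcendence degree $3g-3$, so they are equal.

The variety $X_\emptyset$ is a fiber of a flat projective family over an étale chart of $\overline{\mathcal M}_g$, whose general fibers are the manifolds $N_{C'}$ [BG, MY]. Since all fibers are integral and normal, the natural isomorphism $\mathcal O(m)\cong\mathcal O(-mK)$ on the generic fiber extends over the family, locally on the base. It agrees up to a unit with the identification coming from the relative stack, as both are isomorphisms at the generic point of every fiber. The same argument applies to the degeneration of $X_\emptyset$ to $X_I$. This proves the first claim, and shows that both families are $\mathbb Q$-Gorenstein. The second claim follows from openness of K-semistability and separatedness of the K-moduli space [Xu2]. ∎

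For any node $e$, let $\bar\lambda_e$ be the limit of the mean of $\lambda_e/m$ over the weightings counted by $\dim R_m$. The normalized weightings fill a polytope of full dimension, with $(2,\dots,2)$ in its interior.

**Lemma 2.2.** *If $e$ is non-separating or balanced, then $\bar\lambda_e=2$. Otherwise $\bar\lambda_e>2$ if $\Lambda$ has odd degree on the side of smaller genus, and $\bar\lambda_e<2$ if not.*

*Proof.* Replacing $\lambda$ by $k-\lambda$ along a cycle of the graph preserves the fusion rules. This settles non-separating nodes. Separating nodes are treated in Appendix A. ∎

From now on $\Lambda$ satisfies (P), the set $I$ consists of the cut nodes, and $X=X_C$. Until Section 6 we assume that $C$ is as in Theorem A.

### 2.3. Elliptic tails

Let $b$ be the node attaching an elliptic tail at a point $x$. On the tail there is a simple bundle with the given determinant, and it is rigid. So we have an open substack on which the data on the tail reduce to a frame of $E_x$ up to scalar. This is the complement of the quadric $Q_b=\{\det=0\}$ in the bundle $\mathbb P(E_x\otimes\mathbb C^2)$.

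The sections of $-mK$ on this substack are
$$\bigoplus_{\lambda_b\text{ even}}V(\dots,\lambda_b;4m)\otimes\mathrm{Sym}^{\lambda_b}\mathbb C^2. \tag{2}$$
Here $\lambda_b\le 4m$, and the summand vanishes along $Q_b$ to order $j_b=(4m-\lambda_b)/2$. By the fusion rules the conformal blocks of the tail have dimension $\lambda_b+1$. Hence (2) is all of $R_m$.

It follows that $X$ does not depend on the tails, and that $G_0=T_0\times\prod_b\mathrm{PGL}_2$ acts on it. By Lemma 2.2 the normalized mean of $j_b$ satisfies
$$\bar j_b<1. \tag{3}$$

The quotient of $\mathbb P(E_x\otimes\mathbb C^2)$ by the diagonal torus is $\mathbb P(E_x)\times\mathbb P(E_x)$. So for the maximal torus $T\subset G_0$, a tail amounts to two flags at the same point $x$, with weights $\mu$ and $k-\mu$. The quadric $Q_b$ becomes the diagonal, and the mean of $\mu/m$ is $2$ by symmetry.

For every component $A$ which is not a tail we thus have a stack of bundles with flags on its normalization. We choose an open substack which is a gerbe over a smooth projective variety $Y_A$.

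- If $A$ has positive geometric genus and odd degree, we require the bundle to be stable. If the degree is even, we require its Hecke transform at one chosen flag to be stable. Then $Y_A$ is a tower of $\mathbb P^1$-bundles over the moduli space $N_A$ of odd degree.
- If $A$ is rational, we make the degree zero by twisting and a Hecke transformation at a single flag. We require the bundle to be trivial, and three chosen flags at distinct points to be distinct. Then $Y_A$ is a power of $\mathbb P^1$. If $A$ lies on a cycle of the dual graph, we fix one, and choose as the first two points those through which it passes.

The only case without a single flag on a rational $A$ is a rational curve with $g$ tails, and there we do not need $Y_A$. The variety $X$ is birational to a $T$-torsor over $Y=\prod_AY_A$.

### 2.4. Reminder on K-stability

For a quasi-monomial valuation $v$ on $X$ we write $\beta(v)=A_X(v)-S_X(v)$. If $X$ is K-semistable then $\beta(v)\ge0$ [BJ].

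Conversely, let a reductive group $G$ act on $X$. By [Zh2, Xu2], the variety $X$ is K-semistable if $\beta(\operatorname{ord}_E)\ge0$ for every $G$-invariant special divisor $E$. It is K-polystable if moreover equality holds only for valuations induced by one-parameter subgroups. A special divisor is rationally connected, since it is dominated by the central fiber of a special test configuration.

**Lemma 2.3.** *Let $v$ be a $T$-invariant quasi-monomial valuation, with restriction $w$ to $Y$. Then*
$$\beta(v)=A_Y(w)-S(w),\qquad S(w):=\lim_m\frac1{m\dim R_m}\max\sum_fw(f),$$
*where the maximum is over bases of $R_m$ consisting of weight vectors, viewed as sections of line bundles on $Y$.*

*Proof.* Trivialize the torsor near the center of $w$, and write $v=(w,\xi)$. For $f\in R_m$ of weight $\chi$, compute the log discrepancy of the volume form $f^{-1/m}$ on both models. This gives
$$A_X(v)-\tfrac1mv(f)=A_Y(w)-\tfrac1mw(f)-\tfrac1m\langle\xi,\chi\rangle.$$
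Now average over a basis compatible with $v$. The mean of $\chi/m$ tends to zero by Lemma 2.2. ∎

## 3. Prym varieties in centers of valuations

We call a component *large* if it is neither an elliptic tail nor a three-pointed rational curve. In this section and the next, $A$ is a large component which has positive geometric genus or lies on a cycle. We use the same letter for its normalization.

Let $\pi\colon\tilde A\to A$ be a connected double cover with involution $\sigma$. It is étale if $A$ has positive genus, and branched over the first two points if $A$ is rational. Choose a preimage $\tilde x$ for every flag. The *Prym locus* $P\subset Y_A$ consists of the bundles $\pi_*L$ with the given determinant, with flags $\ker((\pi_*L)_x\to L_{\tilde x})$.

In the rational case $P$ is a point. In the étale case it has at most two components $P^\pm$, and the group $J(A)[2]$ permutes them transitively.

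**Proposition 3.1.** *There is a group $G$ acting on $X$, containing $G_0$ with finite index, with the following property. If $E$ is a rationally connected $G$-invariant divisor over $X$, then its center $Z$ on $Y_A$ contains a Prym locus. If $A$ has positive genus, then $G$ contains lifts of $J(A)[2]$ acting only on the factor $Y_A$ of $Y$.*

*Proof.* Suppose that $A$ is rational. Apply Hecke transformations at both branches of every node of the chosen cycle, and twist by line bundles to restore the determinants. This gives an automorphism of $R$ which normalizes $G_0$ and has finite order modulo $G_0$. Let $G$ be the group they generate.

Put the first three points at $0,\infty,1$, and likewise their flags. If the other flags have coordinates $t_i$ and lie over the points $x_i$, the automorphism acts on $Y_A$ by
$$t_i\mapsto x_i/t_i. \tag{4}$$
It has a fixed point on $Z$, by the holomorphic Lefschetz formula on an equivariant resolution. Each fixed point $t_i=\pm\sqrt{x_i}$ is a Prym locus.

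Suppose now that $A$ has positive genus, and let $G$ be generated by $G_0$ and lifts of $J(A)[2]$. The fixed locus in $Y_A$ of a non-zero $a\in J(A)[2]$ is the union of the Prym loci for the cover defined by $a$, and it is finite étale over $N_A^a$. In genus one it is finite, and we conclude as before.

In genus $h+1\ge2$ we follow [CR, Proposition 2.2]. Let $\tilde Z$ be an equivariant resolution of $Z$, with its map $p$ to $N_A$, and let $\mathcal V=[\mathrm Rp_*\mathcal O_{\tilde Z}]$ in equivariant K-theory. Choose $b,b'\in J(A)[2]$ with non-trivial Weil pairing.

We use the following facts from [NR], see also [CR, §2.3]. The fixed locus $F=N_A^b$ is an abelian variety of dimension $h$ with a principal polarization $\Xi$, and its conormal bundle satisfies $\operatorname{ch}\bigwedge^\bullet\mathcal N^\vee=4^he^{-4\Xi}$. The group $H=\langle b,b'\rangle^\perp$ acts on $F$ as the group of 2-torsion translations, and $b'$ acts by inversion.

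Let $\mathcal E$ be the difference of the two $b$-eigenparts of $\mathcal V|_F$. The Lefschetz formula gives
$$1=\operatorname{tr}\bigl(b\mid\mathrm H^\bullet(\tilde Z,\mathcal O)\bigr)=4^{-h}\chi(F,\mathcal E\otimes[2]^*\Xi).$$
Since $H$ acts freely, the $H$-invariant part of the Euler characteristic on the right has virtual dimension one. So $b'$ has odd trace on it, and some $b'+c$ with $c\in H$ has non-zero trace on the whole Euler characteristic.

The fixed points of $b'+c$ on $F$ are isolated, so it has non-zero trace on the fiber of $\mathcal E$ at one of them. Thus $a=b+b'+c\neq0$ has non-zero trace on a fiber of $\mathcal V$. As $N_A^a$ is connected, this holds at all of its points.

By the localization theorem, this trace vanishes outside $p(\tilde Z^a)$. Hence $Z^a$ dominates $N_A^a$, so $Z$ contains a component of a Prym locus. By invariance it contains the whole locus. ∎

## 4. Orders of vanishing along a Prym locus

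Fix a Prym locus $P$. At each tail, its two flags are either equal or distinct. Let $\Delta\subset Y_A$ be the intersection of the diagonals containing $P$. It is open in the stack $\mathcal B$ obtained by identifying the equal flags. In this section $V(\lambda;k)=\mathrm H^0(\mathcal B,L_{\lambda;k})$.

Let $r$ be the codimension of $P$ in $\Delta$. As $A$ is large, we have $r\ge2$, unless $A$ is rational and $\Delta=\mathbb P^1$ parametrizes the fourth of four flags.

Fix $z^+\in P^+$. If there is a second component, let $z^-\in P^-$ be a translate of $z^+$ under $J(A)[2]$, and transport all choices from $z^+$ to $z^-$.

The locus $P$ is open and closed in the fixed locus of an involution, so its conormal space is the $(-1)$-eigenspace. Hence a conormal vector is a Higgs field, with at most simple poles at the marked points, of the form
$$\pi^*\phi=\begin{pmatrix}0&s\\ \sigma^*s&0\end{pmatrix}. \tag{5}$$
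In particular $\operatorname{tr}\phi^2\neq0$ if $\phi\ne0$. The *normal symbol* of a differential operator is the restriction of its symbol to the conormal space.

**Lemma 4.1.** *There is a pair $(\lambda_0;k_0)$ such that, for all $(\lambda;k)$ with $k\ge0$ and all $j$, every form of degree $j$ on the conormal space at $z^+$ or at $z^-$ is the normal symbol of a differential operator of order $\le j$ which is regular at $z^\pm$ and maps $V(\lambda;k)$ to $V(\lambda+\lambda_0;k+k_0)$.*

*Proof.* Let $S$ be a small affine base of a versal deformation of $A$ with its marked points and tangent vectors at them. We work on the relative stack over $S$. Every section on the central fiber extends, since conformal blocks form vector bundles.

For each vector field $\theta$ on $S$, the Segal–Sugawara construction gives a heat operator $\nabla_\theta$ on $L_{\lambda;k}$ [TUY, La, BZF]. It is a differential operator of order two with $[\nabla_\theta,h]=\theta(h)$ for $h\in\mathcal O(S)$. Its principal symbol is $\frac c{k+2}q_\theta$, where $c\ne0$ is a constant and $q_\theta(\phi)$ is the pairing of $\operatorname{tr}\phi^2$ with the Kodaira–Spencer class of $\theta$. The construction takes place at an auxiliary point of the curve, so it applies to any flags and weights.

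By (5) the quadrics $q_\theta$ have no common non-trivial zero on the conormal space. So its polynomial ring is generated, as a module over the subring they generate, by forms of degree at most some $j_0$.

For $j\le j_0$, choose rational trivializations of a basis of the line bundles on which $-1$ acts trivially, and a rational frame of the relative tangent bundle, all regular and invertible at $z^\pm$. Monomials of degree $\le j_0$ in these vector fields act on every such $L_{\lambda;k}$, and the other line bundles have no sections. Changing a trivialization only adds logarithmic derivatives. Hence the poles of these operators are bounded by one effective divisor, which avoids $z^\pm$ and is independent of $(\lambda;k)$. Let $L_{\lambda_0;k_0}$ be its class. After enlarging the divisor we have $k_0>0$.

If $D$ is an $\mathcal O_S$-linear operator of order $\le j$ from $L_{\lambda;k}$ to $L_{\lambda+\lambda_0;k+k_0}$, then $\nabla_\theta D-D\nabla_\theta$ is again $\mathcal O_S$-linear. It has order $\le j+2$ and symbol
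$$c\Bigl(\frac1{k+k_0+2}-\frac1{k+2}\Bigr)q_\theta\cdot\operatorname{symb}(D).$$
The lemma follows by induction on $j$. ∎

**Hecke curves.** For a general $\tilde y\in\tilde A$ over $y\in A$, let $E'=\pi_*L(-\tilde y)$. The bundles of the given determinant between $E'$ and $E'(y)$ form a curve $\mathbb P^1\to\mathcal B$, on which $L_{\lambda;k}$ has degree $k$. It passes through $P$ at two parameter values, corresponding to $\pi_*L$ and $\pi_*L(\sigma\tilde y-\tilde y)$.

Its tangent vector at $\pi_*L$ pairs with (5) by evaluating $s$ at a point over $y$. Hence the normal components $\gamma(\tilde y)$ of these vectors span the normal space. In a local parameter $\tau$ at a general point of $\tilde A$, we can therefore choose a basis of the normal space at $z^+$ with
$$\gamma(\tau)=\sum_{i=0}^{r-1}\bigl(\tau^i+O(\tau^r)\bigr)e_i. \tag{6}$$
Choose coordinates $(x,y)$ on $\Delta$ at $z^+$ with $P=\{y=0\}$ and $\partial/\partial y_i=e_i$ there.

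**Leading terms.** We order the monomials $y^u$ of a given degree first by $\sum iu_i$, then by $-\sum i^2u_i$, and then lexicographically.

Let $0\ne f\in V(\lambda;k)$ have order $t$ along $P$. Put $\epsilon=+$ if its order along $P^+$ is $t$, and $\epsilon=-$ otherwise. At $z^\epsilon$ write
$$f=\sum_\alpha x^\alpha F_\alpha(y)+O(y^{t+1}),\qquad\deg F_\alpha=t.$$
Let $\alpha$ be minimal in the graded lexicographic order with $F_\alpha\ne0$, and let $y^u$ be the smallest monomial of $F_\alpha$. We call $(\epsilon,\alpha,u)$ the *index* of $f$.

Ordering by $(t,\epsilon,\alpha,u)$ defines a complete flag in $V(\lambda;k)$. So the set $\Gamma(\lambda;k)$ of indices has $\dim V(\lambda;k)$ elements.

**Proposition 4.2.** *Let $K=\lfloor(k+k_0)/2\rfloor$ and $V'=V(\lambda+\lambda_0;k+k_0)$. If $r\ge2$ and $|i-i'|=1$, then*
$$\sum_{\Gamma(\lambda;k)}(2u_i+u_{i'})\le K\dim V'.$$
*If $r=1$, then $\sum_{\Gamma(\lambda;k)}2u_0\le\min(K,\lambda_4)\dim V'$.*

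*Proof.* Let $f$ be as above and $F=F_\alpha$. Take an operator $D$ from Lemma 4.1 with normal symbol $\rho$ of degree $j$ at $z^\epsilon$. Then $Df\in V'$ has order at least $t-j$ along $P$, and larger order along $P^+$ if $\epsilon=-$. Its part of degree $t-j$ in $y$ begins with $x^\alpha\rho(\partial)F$.

Taking monomials for $\rho$, we see that $(\epsilon,\alpha,u')$ is an index for $V'$ whenever $0\le u'\le u$ coordinatewise. So the set $\overline\Gamma$ of all these triples has at most $\dim V'$ elements.

Now suppose that $t-j=K+1$. On each Hecke curve the section $Df$ has degree $k+k_0$, and vanishes to order at least $K+1$ at two points. So it vanishes identically. This holds for the Hecke curves through all points of $P$, and taking the lowest term in $x$ gives $(\rho(\partial)F)(\gamma(\tau))=0$. As $\rho$ is arbitrary,
$$\partial_{\gamma(\tau)}^{K+1}F=0. \tag{7}$$
This is also true, trivially, when $t\le K$.

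Let $r\ge2$. We deduce from (7) the difference condition of Feigin–Stoyanovsky [FS],
$$u_i+u_{i+1}\le K. \tag{8}$$
If it fails, choose $u'\le u$ of degree $K+1$ supported on $\{i,i+1\}$, and let $n=\sum lu'_l$. By (6), $\partial^{u'}$ is the largest monomial in the coefficient of $\tau^n$ in $\partial_{\gamma(\tau)}^{K+1}$. So $y^{u-u'}$ occurs when this coefficient is applied to $F$, contradicting (7).

Condition (8) also holds on $\overline\Gamma$. When the other entries are fixed, $u_i$ runs through an interval starting at $0$ and ending at or before $K-u_{i'}$. Summing over $\overline\Gamma\supset\Gamma(\lambda;k)$ gives the first claim.

If $r=1$, then $u_0\le K$ by (7), and $u_0\le\lambda_4$ because $\lambda_4$ is the degree of $L_{\lambda;k}$ on $\Delta$. We conclude in the same way. ∎

## 5. K-semistability of the limits

We first treat the valuations which only see the weights, and then remove the large components one at a time.

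### 5.1. Valuations determined by weights

Let $B_0\subset G_0$ be a Borel subgroup. By (1) and (2), its eigenspaces in $R$ are the products $\bigotimes_AV_A(\lambda;4m)$, with one flag at each tail. So $\mathbb C(X)^{B_0}$ is the function field of the product of the parabolic moduli spaces of the large components.

**Lemma 5.1.** *Let $v$ be a $G_0$-invariant divisorial valuation which is trivial on $\mathbb C(X)^{B_0}$. Then $\beta(v)\ge0$, with equality only if $v$ is induced by a one-parameter subgroup of $T_0$.*

*Proof.* On $B_0$-eigenvectors, $v$ is a linear function of $(\lambda,m)$. Let $\xi_b$ be the coefficient of $\lambda_b$, for a tail $b$ attached at $x$.

There are eigenvectors $f,f'$ whose divisors on a general fiber $\mathbb P(E_x)$ are not proportional. If $x$ lies on a large component, take two of the same weight whose ratio is not constant on the fiber. If $x$ lies on a three-pointed rational component, the divisor is supported at two points, and the ratio of the multiplicities varies with $\lambda$.

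The Jacobian of these two binary forms gives a non-zero eigenvector in the product of the $G_0$-modules generated by $f$ and $f'$. Its weight is that of $ff'$, with $\lambda_b$ lowered by $2$. Since $v$ is constant on the non-zero elements of an irreducible module, we get $a_b:=-2\xi_b\ge0$.

An invariant valuation is determined by its values on eigenvectors. So $v$ is a twist, by a cocharacter of $T_0$, of the monomial valuation with weights $a_b$ along the divisors $Q_b$. The computation in Lemma 2.3 gives $\beta(v)=\sum_ba_b(1-\bar j_b)$, and we conclude by (3). ∎

### 5.2. Refinement along a Prym locus

Write $Y=Y_A\times Y'$. Let $w$ be a non-trivial divisorial valuation on $Y$ with integer values, whose center on $Y_A$ contains a Prym locus $P$. Let $d=(d_b)$ be local equations of the diagonals containing $P$, and extend the coordinates $(x,y)$ to $Y_A$.

Let $f$ be a section of a line bundle on $Y$, defined near $\{z^+\}\times Y'$. Take its lowest terms successively in each $d_b$, in the degree in $y$, in $x^\alpha$, and in $y^u$. The result is $d^jx^\alpha y^uf'$, where $f'$ is a section on $Y'$.

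**Lemma 5.2.** *If $z^+\in P^+$ is very general, there are numbers $a_b,c_i\ge0$ and a possibly trivial quasi-monomial valuation $w'$ on $Y'$ such that*
$$\sum a_b+\sum c_i+A_{Y'}(w')\le A_Y(w),$$
*and for all $f$,*
$$w(f)\le\sum a_bj_b+\sum c_iu_i+w'(f').$$

*Proof.* Let $\mathfrak a_t=\{w\ge t\}$ for $t\in\mathbb N$. Taking lowest terms in the $d_b$ and in the degree in $y$ degenerates $\mathfrak a_t$ to an ideal on a vector bundle over $P^+\times Y'$. Choose $z^+$ such that all the corresponding subschemes are flat over $P^+$ at $z^+$.

Restrict to the fiber over $z^+$, and take lowest terms in $y^u$. This gives a graded sequence of ideals $\mathfrak b_t$ on $\operatorname{Spec}\mathbb C[d,y]\times Y'$. By flatness, $f\in\mathfrak a_t$ implies $d^jy^uf'\in\mathfrak b_t$.

Since $Y'$ is projective, the center of $w$ meets $\{z^+\}\times Y'$. There we have $\operatorname{lct}(\mathfrak a_t)\le A_Y(w)/t$. Degeneration and restriction to a fiber do not increase log canonical thresholds, so $\operatorname{lct}(\mathfrak b_\bullet)\le A_Y(w)$.

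By [Xu1] there is a quasi-monomial valuation $\nu$ with $\nu(\mathfrak b_t)\ge t$ for all $t$ and $A(\nu)\le A_Y(w)$. Put $a_b=\nu(d_b)$, $c_i=\nu(y_i)$ and $w'=\nu|_{Y'}$. The second inequality is then clear.

For the first, take a log smooth model of $Y'$ on which $w'$ is monomial. Its boundary and the coordinate hyperplanes form a simple normal crossing divisor, which gives $A(\nu)\ge\sum a_b+\sum c_i+A_{Y'}(w')$. ∎

### 5.3. Proof of Theorem A

By Proposition 2.1 it suffices to prove the statements about stability. We use induction on the number of large components. If there are none, then $\mathbb C(X)^{B_0}=\mathbb C$, and $X$ is K-polystable by Lemma 5.1.

**A rational curve with four tails.** Here $g=4$, and the central component $A$ has odd degree. A general parabolic structure on $\mathcal O\oplus\mathcal O(1)$ at the divisor $D$ of the four points is a point of
$$\mathbb P\,\mathrm H^1(A,\mathcal O(1)(-D))\cong A.$$
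The Klein four-group of automorphisms of $(A,D)$ acts on $X$, since $X$ does not depend on the tails. It has no fixed point on $A$. So a valuation invariant under this group and $G_0$ is trivial on $\mathbb C(X)^{B_0}=\mathbb C(A)$. By Lemma 5.1, $X$ is K-polystable.

**The induction step.** In all other cases, a large component $A$ has positive genus or lies on a cycle. We first degenerate $A$ to a union of three-pointed rational curves without creating separating nodes. To do this, trade the genus for loops. Then split any vertex of valence at least four so that the two branches of some cycle through it lie on different sides.

The resulting curve $C'$ satisfies the assumptions of the theorem and has fewer large components. So $X_{C'}$ is K-semistable. By factorization, the weights on $Y'$ have the same multiplicities for $C$ and $C'$. Lemma 2.3, applied to $X_{C'}$, therefore gives
$$S(w')\le A_{Y'}(w') \tag{9}$$
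for every quasi-monomial valuation $w'$ on $Y'$.

Let $G$ be as in Proposition 3.1, let $v$ be the valuation of a $G$-invariant special divisor, and let $w$ be its restriction to $Y$. If $w$ is trivial, then $v$ comes from $T$ and $\beta(v)=0$. Otherwise Proposition 3.1 provides a Prym locus in the center, and we apply Lemma 5.2. By invariance under $J(A)[2]$, the same inequality holds at $z^-$ with the same $a_b$, $c_i$ and $w'$.

Each weight space of $R_m$ is a tensor product of a space of sections on $Y_A$ and one on $Y'$. Filter the first factor by the orders $j_b$, whose graded pieces are spaces $V(\lambda;4m)$ as in Section 4, and then by indices. Choose a basis of the product compatible with both this filtration and $w$. For fixed $j$ and a fixed index, the leading coefficients $f'$ form a basis of the second factor. Summing the inequality of Lemma 5.2, we obtain
$$S(w)\le\sum a_b\bar j_b+\sum c_i\bar u_i+S(w'), \tag{10}$$
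where $\bar u_i$ is the upper limit of the mean of $u_i/m$ over the basis of $R_m$.

We claim that $\bar u_i<1$. By the fusion rules, $\dim V'-\dim V(\lambda;4m)=O(m^{\dim\Delta-1})$ uniformly in $\lambda$. So we may replace $\dim V'$ by $\dim V(\lambda;4m)$ when averaging Proposition 4.2. Note also that $K/m\to2$.

Let $r\ge2$. All entries of the weights and indices are $O(m)$, so only a proportion $O(\eta)$ of the basis has $u_{i'}\le\eta m$. Hence the mean of $u_{i'}/m$ is bounded away from zero, and $\bar u_i<1$. If $r=1$, a positive proportion of the basis has $\lambda_4\le(2-\eta)m$ for some $\eta>0$, with the same conclusion.

Combining Lemmas 2.3 and 5.2 with (3), (9) and (10), we get
$$\beta(v)\ge\sum a_b(1-\bar j_b)+\sum c_i(1-\bar u_i)\ge0.$$
So $X$ is K-semistable.

If $\beta(v)=0$, then all $a_b$ and $c_i$ vanish. Applying Lemma 5.2 to local functions on $Y_A$ shows that $w$ is trivial on $\mathbb C(Y_A)$. If $A$ is the only large component, this field contains $\mathbb C(X)^{B_0}$. By Lemma 5.1, $v$ then comes from $T_0$, and $X$ is K-polystable. ∎

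## 6. The boundary of the K-moduli space

### 6.1. Proof of Theorem B

Let $C$ consist of two smooth components meeting at a node $b$. As in Section 2.3, the gluing maps form the complement of a quadric $Q$ in a $\mathbb P^3$-bundle. The summand of $R_m$ of weight $\lambda_b$ vanishes along $Q$ to order $(4m-\lambda_b)/2$. Hence
$$\beta(\operatorname{ord}_Q)=\tfrac12(\bar\lambda_b-2).$$
By Lemma 2.2 this is negative for the parity opposite to (P).

For the parity (P), the case $i=1$ is contained in Theorem A. For $i\ge2$, by openness it suffices to prove K-semistability for one curve in $\Delta_i$. We take a curve with trivalent dual graph in which $b$ is the only separating node.

After cutting the other nodes, the only connected component with moduli consists of the two lines through $b$. After Hecke transformations both lines have degree zero. Let $z_1,z_2$ and $z_3,z_4$ be their flags, with weights $\mu_1,\dots,\mu_4$. Let $Y=\mathbb P^1$ be the locus where the bundle is trivial and $z_1,z_2,z_3$ are distinct, with coordinate $z_4$. The proof of Lemma 2.3 applies, so we need $S(\operatorname{ord}_z)\le1$ for all $z\in Y$.

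The conformal blocks are spanned by the classical invariants whose intermediate weight $\lambda_b$ lies below the bound given by the fusion rules. Such an invariant vanishes at $z_3$ to order $(\mu_3+\mu_4-\lambda_b)/2$. So
$$S(\operatorname{ord}_{z_3})=2-\bar\lambda_b/2<1.$$

Each space is a complete linear system plus a fixed part supported at $z_1,z_2,z_3$. The fixed multiplicities at $z_1$ and $z_2$ are
$$\max\bigl(0,\tfrac12(\mu_4-\mu_3\pm(\mu_1-\mu_2))\bigr).$$
Replacing $\lambda$ by $k-\lambda$ along a cycle through the first line exchanges them. Hence $S(\operatorname{ord}_{z_1})=S(\operatorname{ord}_{z_2})$, and this number bounds $S(\operatorname{ord}_z)$ for all $z\ne z_3$. A basis compatible with both points shows that twice this number is at most $\bar\mu_4=2$. ∎

### 6.2. Proof of Theorem C

By Theorem A, $\kappa$ extends to a morphism $\overline M_g\to\mathcal K_g$. It is surjective because $\overline M_g$ is proper.

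For $g\le4$, the cone of curves of $\overline M_g$ is generated by its one-dimensional strata. This is due to Faber, see [GKM]. These strata are families of elliptic tails, which $\kappa$ contracts by Section 2.3, and families in which the cross-ratio $x$ of a four-pointed rational component varies. We show that the latter are not contracted.

For such a curve, $X_C$ is K-polystable by Theorem A. If $\kappa$ were constant on the family, all these varieties would be isomorphic. The actions of the reductive group $G_0$ on a fixed Fano variety fall into countably many conjugacy classes. So uncountably many values of $x$ would give isomorphic multigraded rings of $B_0$-eigenvectors.

The graded pieces of this ring are the spaces $V(\lambda;k)$ of the four-pointed line, on which we may assume that the degree is even. They are complete linear systems on $\mathbb P^1$ with fixed parts at $0,1,\infty,x$. The multiplicities are the positive parts of the three functions
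$$\tfrac12(\lambda_i+\lambda_4-\lambda_j-\lambda_l),\qquad\{i,j,l\}=\{1,2,3\},$$
and of $\tfrac12(\lambda_1+\dots+\lambda_4)-k$. The first three conditions are classical, and the fourth follows from them by (4). The fusion rules show that there are no others.

The weights which occur fill a neighborhood of the ray through $(2,2,2,2;4)$, or its intersection with a hyperplane if two of the points form a node. In both cases all four linear functions change sign. So $0,1,\infty,x$ are exactly the points at which the fixed multiplicity is not linear in $(\lambda;k)$. The ring therefore determines $x$ up to finitely many choices, which is a contradiction.

Thus $\kappa$ contracts exactly the ray of elliptic tails. The contraction of this ray is $\overline M_g\to\overline M_g^{\,\mathrm{ps}}$ [HH, HL]. The induced morphism $\overline M_g^{\,\mathrm{ps}}\to\mathcal K_g$ is finite and birational, and its source is normal. Hence it is the normalization. ∎

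**Remark 6.1.** For $g\ge5$, two kinds of curves are not covered by Theorem A. The first have an unbalanced separating node with both sides of genus at least two, and Theorem B treats only the general ones. The second have a rational component all of whose nodes are separating, and there Proposition 3.1 has no symmetry to use. We expect $X_C$ to be K-semistable in these cases too.

## Appendix A. The mean weight at a separating node

We complete the proof of Lemma 2.2. For $a\in[0,1]$ and $h\ge1$ put
$$s_h(a)=\sum_{n\text{ odd}}\frac{\sin n\pi a}{n^{2h-1}},\qquad t_h(a)=\sum_{n\text{ even}}\frac{\sin n\pi a}{n^{2h-1}},$$
where $n$ runs over positive integers.

Consider a curve of genus $h$ with one marked point of even weight $ak$. By the Verlinde formula, the dimension of its conformal blocks is asymptotically proportional to $s_h+t_h$ in even degree, and to $s_h-t_h$ in odd degree. So if the odd side of the node has genus $h$ and the even side has genus $h'$, then $\lambda_e/k$ has density proportional to $(s_h-t_h)(s_{h'}+t_{h'})$.

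Under $a\mapsto1-a$ the functions $s_h$ are symmetric and the functions $t_h$ are antisymmetric. Hence $\bar\lambda_e-2$ has the sign of $I(h,h')-I(h',h)$, where
$$I(h,h')=\frac{\pi^2}4\int_0^1\bigl(\tfrac12-a\bigr)t_hs_{h'}\,\mathrm da=\sum_{n\text{ even},\ l\text{ odd}}\frac1{n^{2h-2}\,l^{2h'-2}\,(n^2-l^2)^2}.$$
The difference vanishes for $h=h'$, and changes sign when $h$ and $h'$ are exchanged. So let $h<h'$.

The term $(n,l)=(2,1)$ gives $I(h,h')\ge\frac49\,4^{-h}$. For even $n$, partial fractions give $\sum_{l\text{ odd}}(n^2-l^2)^{-2}=\pi^2/(16n^2)$. Therefore
$$I(h',h)\le4^{-h}\sum_{n\text{ even}}\frac{\pi^2}{16n^2}=\frac{\pi^4}{384}\,4^{-h}<\frac49\,4^{-h},$$
and $\bar\lambda_e>2$. ∎

## References

[AZ] H. Abban, Z. Zhuang, *K-stability of Fano varieties via admissible flags*, Forum Math. Pi 10 (2022).

[BF] P. Belkale, N. Fakhruddin, *Triviality properties of principal bundles on singular curves*, Algebr. Geom. 6 (2019).

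[BG] P. Belkale, A. Gibney, *On finite generation of the section ring of the determinant of cohomology line bundle*, Trans. Amer. Math. Soc. 371 (2019).

[BGM] P. Belmans, S. Galkin, S. Mukhopadhyay, *Graph potentials and symplectic geometry of moduli spaces of vector bundles*, arXiv preprint (2022).

[BJ] H. Blum, M. Jonsson, *Thresholds, valuations, and K-stability*, Adv. Math. 365 (2020).

[BZF] D. Ben-Zvi, E. Frenkel, *Geometric realization of the Segal–Sugawara construction*, London Math. Soc. Lecture Note Ser. 308 (2004).

[CR] I. Cheltsov, J. Ross, *K-stability of moduli spaces of rank-two bundles over curves*, arXiv:2612.49442.

[FS] B. Feigin, A. Stoyanovsky, *Functional models for representations of current algebras and semi-infinite Schubert cells*, Funct. Anal. Appl. 28 (1994).

[GKM] A. Gibney, S. Keel, I. Morrison, *Towards the ample cone of $\overline M_{g,n}$*, J. Amer. Math. Soc. 15 (2002).

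[GOST] Y. Gongyo, S. Okawa, A. Sannai, S. Takagi, *Characterization of varieties of Fano type via singularities of Cox rings*, J. Algebraic Geom. 24 (2015).

[HH] B. Hassett, D. Hyeon, *Log canonical models for the moduli space of curves: the first divisorial contraction*, Trans. Amer. Math. Soc. 361 (2009).

[HL] D. Hyeon, Y. Lee, *Log minimal model program for the moduli space of stable curves of genus three*, Math. Res. Lett. 17 (2010).

[Ke] J. Keller, *The birational geometry of K-moduli spaces*, PhD thesis, University of California, San Diego (2024).

[La] Y. Laszlo, *Hitchin's and WZW connections are the same*, J. Differential Geom. 49 (1998).

[LS] Y. Laszlo, C. Sorger, *The line bundles on the moduli of parabolic G-bundles over curves and their sections*, Ann. Sci. École Norm. Sup. 30 (1997).

[Ma] C. Manon, *The algebra of conformal blocks*, J. Eur. Math. Soc. 20 (2018).

[MN] D. Mumford, P. Newstead, *Periods of a moduli space of bundles on curves*, Amer. J. Math. 90 (1968).

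[MY] H.-B. Moon, S.-B. Yoo, *Finite generation of the algebra of type A conformal blocks via birational geometry II: higher genus*, Proc. London Math. Soc. 120 (2020).

[NR] M. S. Narasimhan, S. Ramanan, *Generalised Prym varieties as fixed points*, J. Indian Math. Soc. 39 (1975).

[Sch] D. Schubert, *A new compactification of the moduli space of curves*, Compositio Math. 78 (1991).

[SS] C. Spotti, S. Sun, *Explicit Gromov–Hausdorff compactifications of moduli spaces of Kähler–Einstein Fano manifolds*, Pure Appl. Math. Q. 13 (2017).

[TUY] A. Tsuchiya, K. Ueno, Y. Yamada, *Conformal field theory on universal family of stable curves with gauge symmetries*, Adv. Stud. Pure Math. 19 (1989).

[Xu1] C. Xu, *A minimizing valuation is quasi-monomial*, Ann. of Math. 191 (2020).

[Xu2] C. Xu, *K-stability of Fano varieties*, Cambridge University Press (2025).

[XZ] C. Xu, Z. Zhuang, *Open problems in K-stability of Fano varieties*, arXiv:2601.15576.

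[Zh1] Z. Zhuang, *Product theorem for K-stability*, Adv. Math. 371 (2020).

[Zh2] Z. Zhuang, *Optimal destabilizing centers and equivariant K-stability*, Invent. Math. 226 (2021).
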